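\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=1.3in,right=1.3in,top=1in,bottom=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\rank}{rank}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title{Whitehead's problem in polynomial time\\ for free groups and graphs of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whitehead's algorithm decides whether two tuples of conjugacy classes in a free group differ by an automorphism. We prove that it runs in polynomial time in every fixed rank. More precisely, in rank $n$, an orbit whose shortest members have length $\ell$ has $O(\ell^{2n-3})$ shortest members. This answers a question of Myasnikov and Shpilrain, with the best possible exponent. We also solve Whitehead's problem in polynomial time in the fundamental group of any finite graph of finite groups.
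\end{abstract}

A finite tuple $W$ of nontrivial conjugacy classes in the free group $F_n$ is \emph{minimal} when no automorphism lowers its \emph{length,} the total length of its cyclically reduced representatives. In 1936 Whitehead \cite{Whitehead} found a finite set of automorphisms with two properties (see also \cite[Section I.4]{LyndonSchupp}). A tuple that is not minimal is shortened by one of them, and two minimal tuples in the same orbit are joined by a sequence of them passing only through minimal tuples. This solves \emph{Whitehead's problem,} the problem of deciding whether two tuples lie in the same $\aut(F_n)$-orbit: shorten both, then search through the minimal tuples.

Shortening takes quadratic time. The cost of the search is governed by the number of minimal tuples in an orbit, for which the obvious bound is exponential. Myasnikov and Shpilrain asked whether, for a single word, this number is polynomially bounded \cite{MS}, \cite[Problem F25]{BMS}. We show that it is.

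\begin{THM}[Free groups]\label{free}
For each $n\ge 2$ there is a constant $C$ such that the $\aut(F_n)$-orbit of a minimal tuple of length $\ell\ge1$ contains at most $C\ell^{2n-3}$ minimal tuples. Consequently Whitehead's algorithm for $F_n$ runs in time $O(\ell^{2n-2})$ on inputs of length $\ell$.
\end{THM}

For a single word in rank two, a polynomial bound is due to Myasnikov--Shpilrain \cite{MS} and the sharp bound to Khan \cite{Khan}. In higher rank, Lee \cite{Lee1,Lee2} obtained the exponent $2n-3$ for words in which no two generators occur equally often, and showed that this exponent cannot be lowered. Kapovich, Schupp and Shpilrain \cite{KSS} proved that the algorithm is fast on generic inputs, and Roig, Ventura and Weil \cite{RVW} made the shortening step polynomial in the rank as well as the length. See \cite{Survey} for a recent survey. To our knowledge, no polynomial-time solution valid for all inputs was previously known in any rank $n\ge3$.

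Like the train track algorithm of Bestvina and Handel \cite{BH}, Whitehead's algorithm improves a marked graph by local moves; this is the point of view of Culler and Vogtmann \cite{CV}. Lyman \cite{Lyman} carried the train track algorithm over to graphs of groups by working equivariantly in their Bass--Serre trees. Working in the same way with Whitehead's problem, we obtain a polynomial bound for all finitely generated virtually free groups.

\begin{THM}[Graphs of finite groups]\label{vfree}
Let $V$ be the fundamental group of a finite, connected graph of finite groups. There is a polynomial-time algorithm which, given two finite tuples of conjugacy classes in $V$, decides whether an automorphism of $V$ takes one to the other.
\end{THM}

Decidability is known here: Dahmani and Guirardel \cite{DG} proved it for all hyperbolic groups, and Krsti\'c, Lustig and Vogtmann \cite{KLV} gave an equivariant Whitehead algorithm. In both of our theorems the group is fixed. We make no claim when it is part of the input.

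The strategy is as follows. A tuple assigns to each edge of a tree a weight, the number of axes crossing it. Minimal tuples lead to trees whose edges are as light as possible. Such a tree is filtered by weight, much as a relative train track map is filtered by strata, and we count these trees by removing a lightest edge and inducting on the rank. Two things must be controlled. First, there may be infinitely many choices for the lightest edge. We show that competing choices are arcs in a surface of bounded complexity whose Dehn twists fix the tuple. Second, the ends of that edge may slide over the heavier part of the tree. We show that each end is confined to a path, of length $O(\ell)$ up to symmetry.

No train track theorem is needed, but we borrow several ideas from the theory of graph cuts. Our optimal trees are versions of those of Gomory--Hu \cite{GH} and Dicks--Dunwoody \cite{DD}. The circular structure of crossing minimum cuts is due to Dinitz--Karzanov--Lomonosov \cite{DKL}; see \cite{EP} for infinite graphs. Lemma~\ref{path} is modelled on the connectivity carcass of Dinitz--Vainshtein \cite{DV}. Cuts in patterns of axes were studied by Cashen--Macura \cite{CM}, and the term ``taut'' follows Thurston \cite{Thurston}. We prove all the forms of these ideas that we use.

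Section~\ref{sec:optimal} constructs optimal trees, and Section~\ref{sec:cuts} produces the surface. Section~\ref{sec:count} carries out the count and proves both theorems.

\section{Optimal Trees}\label{sec:optimal}

In this section we define optimal trees, show that local moves find and connect them, and relate them to minimal tuples. Throughout, $G$ is a nontrivial finitely generated free group and $\partial G$ is its space of ends.

\paragraph{Cuts and splittings.}
A \emph{cut} is a clopen set $A\subset\partial G$. Its \emph{sides} are $A$ and $A^c$. It is \emph{proper} if both sides are nonempty, and it \emph{separates} a set if both sides meet that set. The \emph{corners} of two cuts are the four intersections of a side of one with a side of the other. The cuts \emph{cross} if all four corners are nonempty, and are \emph{nested} otherwise.

A \emph{splitting} is a minimal action of $G$ on a simplicial tree, not a point, with trivial edge stabilizers. It is a \emph{free tree} if the action is free. An oriented edge $e$ of a splitting determines a proper cut $X_e$, consisting of the ends of $G$ that lie beyond $e$. We often identify $e$ with $X_e$. A \emph{direction} at a vertex is an oriented edge beginning there.

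When $G$ has rank $m\ge2$, splittings are assumed to have no vertices of valence two unless we say otherwise. They then correspond to nonempty $G$-invariant families of pairwise nested proper cuts, closed under complement \cite[Chapter II]{DD}. Collapsing edges corresponds to passing to a subfamily, and refining to enlarging the family. There are at most $3m-3$ orbits of edges. A free tree has boundedly many collapses and refinements, where \emph{bounded} always means bounded in terms of the rank. Two free trees are \emph{compatible} if they have a common refinement.

\begin{lem}\label{small}
Let $\mathcal A$ be a family of at least two cuts which is connected under the relation of crossing. If a proper cut $Z$ is nested with every member of $\mathcal A$, then one side of $Z$ is separated by no member of $\mathcal A$.
\end{lem}

\begin{proof}
For each $A\in\mathcal A$ choose a side of $Z$ that $A$ does not separate. If $A$ and $A'$ receive different sides, then a side of $A$ and a side of $A'$ cover $\partial G$, so $A$ and $A'$ do not cross. Hence all choices agree.
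\end{proof}

\paragraph{Networks.}
A \emph{network} over $G$ is a graph $N$, not necessarily connected, on which $G$ acts freely and cocompactly. Let $\widehat N$ be its vertex set compactified by $\partial G$, so that $g_is\to\xi$ whenever $g_i\to\xi$. For a clopen set $P\subset\widehat N$, let $\delta(P)$ be the finite number of edges with exactly one endpoint in $P$. The \emph{weight} of a cut $A$ is
\[ c(A)=\min\{\delta(P) : P\subset\widehat N\text{ clopen},\ P\cap\partial G=A\}. \]
We have $c(A)=c(A^c)$ and
\begin{gather}
c(A\cap B)+c(A\cup B)\le c(A)+c(B),\label{sub}\\
c(A_1\cap A_2\cap A_3)+\sum_{i=1}^3c\Big(A_i\setminus\bigcup_{j\ne i}A_j\Big)\le\sum_{i=1}^3c(A_i).\label{star}
\end{gather}
Indeed, both inequalities hold for $\delta$, as one checks one edge at a time, and they pass to the minimum. For \eqref{star} the point is that the four sets on the left correspond to vertices of the cube $\{0,1\}^3$ at pairwise distance two. By symmetry, \eqref{sub} applies to either pair of opposite corners. The network is \emph{positive} if every proper cut has positive weight.

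A \emph{symmetry} of $N$ is a pair $(\Phi,\theta)$, where $\Phi\in\aut(G)$ and $\theta$ is an automorphism of $N$ which induces the identity on $G\backslash N$ and is \emph{$\Phi$-twisted equivariant:} $\theta(gs)=\Phi(g)\theta(s)$. On each component of $N$, the map $\theta$ agrees with an element of $G$. So $\Phi$ is part of a symmetry exactly when it agrees with an inner automorphism on the stabilizer of each component. In that case we call $\Phi$ a symmetry too. Symmetries preserve $c$.

A tuple $W=([w_1],\dots,[w_r])$ determines a network $N_W$, the disjoint union over $j$ of the graphs with vertex set $G$ and edges from $g$ to $gw_j$. Its components are lines, and $c(A)$ is the number of lines whose two ends are separated by $A$. In a free tree $T$, the sum of the weights of the edges of $G\backslash T$ is the total length of the immersed loops representing $W$. The symmetries are the automorphisms fixing each $[w_j]$.

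\begin{ex}\label{example}
Let $G=\langle a,b\rangle$ and $q\ge3$. The cyclic words $ba^pba^{p-q}$, for $0\le p\le q$, are distinct and minimal, and $b\mapsto ba$ carries each to the next. For any one of them, the edges of the Cayley tree labeled $b$ have weight $2$ and those labeled $a$ have weight $q$.

For the commutator $[a,b]$, both kinds of edge have weight $2$. So does the edge of the splitting dual to any essential simple arc in the one-holed torus. These splittings are infinite in number but form one orbit under symmetries.
\end{ex}

\paragraph{Improving a tree.}
For the rest of this section, let $F$ be a free group of rank $n\ge2$ which is normal of finite index in a group $V$. The case $V=F$ is allowed. A \emph{$V$-tree} is a free $F$-tree whose family of cuts is invariant under the action of $V$ on $\partial F$. After inverted edges are subdivided, these are Bass--Serre trees of graphs of finite groups with fundamental group $V$.

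Let $c$ be the weight of a network over $F$, and assume that it is $V$-invariant. We also allow $c$ to be an ordered pair of such weights, with values ordered lexicographically. For distinct $\xi,\eta\in\partial F$, let $\kappa(\xi,\eta)$ be the least weight of a cut separating them. For a free tree $T$, let $\kappa_T(\xi,\eta)$ be the least weight of an edge on the line joining them. Thus $\kappa\le\kappa_T$, and refining $T$ cannot increase $\kappa_T$.

An edge is \emph{active} if it is a lightest edge of some line. The inactive edges form a forest in $F\backslash T$. Collapsing them gives a free tree with the same function $\kappa_T$ and with all edges active. We call $T$ \emph{optimal} if all its edges are active and $\kappa_T=\kappa$.

\begin{lem}\label{improve}
Let $T$ be a $V$-tree whose edges are all active. If $T$ is not optimal, then some $V$-tree $T_1$ refining $T$ has $\kappa_{T_1}\ne\kappa_T$.
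\end{lem}

\begin{proof}
Call a cut $A$ \emph{light} if it separates two ends $\xi,\eta$ with $c(A)<\kappa_T(\xi,\eta)$. Light cuts exist by assumption.

Given a cut $A$, take a smallest finite subtree such that $A$ separates none of the half-trees hanging off it. Its edges are exactly the edges of $T$ crossing $A$. So these are finite in number, and if there are none, then $A$ is a union of directions at one vertex.

Choose a light cut $A$ crossing as few edges as possible, with $\xi,\eta$ as above. Suppose it crosses an edge $X$. By Lemma~\ref{small}, each corner of $A$ and $X$ crosses fewer edges than $A$. Hence no corner is light, and neither is $X$. Since $X$ is active, there are ends $s\in X$ and $t\notin X$ with $\kappa_T(s,t)=c(X)$. Let $P$ and $Q$ be the corners containing $s$ and $t$, and let $P'$ and $Q'$ be the corners opposite them. Then $c(P),c(Q)\ge c(X)$, so \eqref{sub} gives $c(P'),c(Q')\le c(A)$.

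If $A$ does not separate $s$ from $t$, then $P'\cup Q'$ is a side of $A$. One of $P',Q'$ then separates $\xi$ from $\eta$ and is light. If $A$ does separate $s$ from $t$, then $P'=Q$ and $Q'=P$. Now $P$, $Q$ and $X$ have weight at most $c(A)$, and $A$ is a Boolean combination of them, so one of them is light. Both cases are contradictory. Hence some light cut is a union of directions at a vertex $v$.

Let $\tau$ be the least weight of such a cut at $v$. Let $D$ be the set of directions at $v$ that begin a ray whose edges all have weight greater than $\tau$. A union of directions separating $D$ has weight at least $\tau$. Equality occurs, and when it does the union is light. Choose such a union $B$ of weight $\tau$, minimal under inclusion.

Suppose that $g\in V$ fixes $v$, and that $gB$ meets $B$ without being equal to it. If $B$ and $gB$ contain the same members of $D$, then $B\cap gB$ and $B\cup gB$ both separate $D$. Otherwise $B\setminus gB$ and $gB\setminus B$ both do, since $B$ and $gB$ contain equally many members of $D$. Either way \eqref{sub} contradicts the minimality of $B$. So the translates of $B$ at $v$ are equal or disjoint. Unions of directions at different vertices are always nested, so adding the $V$-orbit of $B$ to $T$ gives the required tree.
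\end{proof}

A \emph{move} replaces $T$ by $T_1$ and then collapses the inactive edges.

\paragraph{Filtrations.}
For each value $\tau$, the edges of $F\backslash T$ of weight greater than $\tau$ form a subgraph. Let $\mathcal F_\tau(T)$ be the free factor system given by its noncontractible components. Two ends lie in the boundary of a common factor exactly when $\kappa_T(\xi,\eta)>\tau$. So a move shrinks every $\mathcal F_\tau$ weakly and some $\mathcal F_\tau$ strictly.

The \emph{complexity} $\sum_i(2\rank G_i-1)$ of a free factor system $\{[G_i]\}$ is strictly monotone and at most $2n-1$. For $1\le j\le 2n-1$, let $\tau_j(T)$ be the least $\tau$ for which $\mathcal F_\tau(T)$ has complexity less than $j$. A move increases no $\tau_j$ and decreases at least one. As the values are well ordered, every sequence of moves is finite.

\begin{prop}\label{connect}
Let $c$ be the $V$-invariant weight of a network over $F$.
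\begin{enumerate}
\item Start with a $V$-tree whose edges have weight at most $\ell$, and collapse its inactive edges. At most $(2n-1)\ell$ moves then lead to an optimal $V$-tree, through trees whose edges have weight at most $\ell$.
\item Any two optimal $V$-trees are joined by a sequence of optimal $V$-trees in which consecutive terms are compatible.
\item A Cayley tree of least total weight among all Cayley trees of $F$ is a collapse of an optimal $F$-tree.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), each $\tau_j$ starts at most $\ell$. The weight of an active edge is a value of $\kappa_T$, which never increases.

For (2), let $T$ and $T'$ be optimal. Regard $T'$ as a network, with weight $c'$. Every proper cut has $c'\ge1$, with equality only for the edges of $T'$. Starting from $T$, collapse inactive edges and perform moves with respect to the pair $(c,c')$. Looking at first coordinates, we see that each resulting tree is optimal for $c$. The least weight of a cut separating $\xi$ from $\eta$ is now $(\kappa(\xi,\eta),1)$. So every edge of the last tree is an edge of $T'$, and the last tree is a collapse of $T'$.

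For (3), take $V=F$ and let $T_0$ be the Cayley tree. In the quotient of any refinement of $T_0$, the new edges form a maximal tree. An old edge $e$ determines an embedded circle whose other edges are new. If one of these were lighter than $e$, exchanging the two would give a rose of smaller total weight. So old edges are active in every refinement, and moves starting from $T_0$ never collapse them.
\end{proof}

\section{Minimum Cuts}\label{sec:cuts}

This section controls the choice of a lightest edge. Let $N$ be a positive network over a free group $G$ of rank $m\ge2$. Let $k>0$ be the least weight of a proper cut, and call the cuts of weight $k$ \emph{minimum cuts.}

\begin{prop}\label{bounded}
The one-edge splittings of $G$ whose edge is a minimum cut fall into at most $K_m$ orbits under the symmetries of $N$, where $K_m$ depends only on $m$.
\end{prop}

Inequalities \eqref{sub} and \eqref{star} give two rules.
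\begin{enumerate}
\item[(R)] If $A$ and $B$ are minimum cuts with $A\cap B\ne\varnothing$ and $A\cup B\ne\partial G$, then $A\cap B$ and $A\cup B$ are minimum cuts.
\item[(S)] For three minimum cuts, one of the four sets on the left of \eqref{star} is empty.
\end{enumerate}

\paragraph{Circular partitions.}
A partition of $\partial G$ into proper cuts $P_1,\dots,P_s$, indexed cyclically, is \emph{circular} if $s\ge4$ and each $P_i\cup P_{i+1}$ is a minimum cut. The corners of two crossing minimum cuts form such a partition. An \emph{interval} is a proper nonempty union of consecutive parts.

\begin{lem}\label{circular}
In a circular partition, a union of parts is a minimum cut if and only if it is an interval. If $B$ is a minimum cut neither side of which lies in a single part, then subdividing by $B$ gives a circular partition.
\end{lem}

\begin{proof}
Intervals are minimum cuts by (R). Suppose that a minimum cut $A$ is a union of parts but not an interval. The maximal intervals inside and outside $A$ alternate, and there are at least four. Let $R_1,\dots,R_4$ be consecutive ones, with $R_2,R_4\subset A$. Then $A$, $R_1\cup R_2$ and $R_2\cup R_3$ violate (S).

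Now suppose that $B$ divides $P_1$ into two pieces. Both sides of $B$ meet $P_1^c$. After possibly exchanging them, $B$ meets $P_2$ and $B^c$ meets $(P_1\cup P_2)^c$. By (R), $B\cap(P_1\cup P_2)$ is a minimum cut, and hence so is $(B\cap P_1)\cup P_2$. Likewise the union of $P_s$ with one of the two pieces is a minimum cut. If the same piece $U$ occurred both times, then $U\cup P_2$, $U\cup P_s$ and $P_1$ would violate (S). So subdividing $P_1$ gives a circular partition. Repeat for each part that $B$ divides.
\end{proof}

\paragraph{Gaps, chords and beads.}
A \emph{crossing class} $\mathcal C$ is a component, containing a crossing pair, of the set of minimum cuts under the relation of crossing. By Lemma~\ref{circular} and induction, each finite connected subfamily containing a crossing pair divides $\partial G$ into a circular partition. These \emph{$\mathcal C$-partitions} are directed by refinement, and by the same lemma refinement respects their cyclic orders up to reversal.

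A \emph{gap} of a partition is the place between two consecutive parts. It determines a gap in every finer partition, and we define the gaps of $\mathcal C$ by passing to the direct limit. They are cyclically ordered up to reversal. Two distinct gaps bound an interval, unique up to complement, which we call their \emph{chord.} Chords are minimum cuts, and two chords cross exactly when their pairs of gaps are linked. A \emph{bead} is a part that is not subdivided in any finer $\mathcal C$-partition.

By Lemma~\ref{small}, a minimum cut outside $\mathcal C$ has a \emph{small side} lying in a single part of every $\mathcal C$-partition.

\begin{lem}\label{beads}
A chord either belongs to $\mathcal C$ or has a bead as a side. A bead crosses no minimum cut. A cut is a bead of at most one crossing class.
\end{lem}

\begin{proof}
The small side of a chord outside $\mathcal C$ is a bead. A bead is nested with the members of $\mathcal C$, which are unions of parts, and with the other minimum cuts, which have small sides.

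Suppose that $I$ is a bead of distinct classes $\mathcal C$ and $\mathcal C'$. Take a $\mathcal C'$-partition with $P_1=I$. The cuts $Z=P_1\cup P_2$ and $Z'=P_s\cup P_1$ cross, so they lie in $\mathcal C'$. In a $\mathcal C$-partition having $I$ as a part, their small sides must be $Z^c$ and $Z'^c$. These overlap and cover $I^c$. So $I^c$ is a single part, which is impossible.
\end{proof}

\paragraph{A maximal splitting.}
Take an optimal $G$-tree $T$, which exists by Proposition~\ref{connect}. Enlarge its family of edges of weight $k$ to a maximal invariant nested family of minimum cuts, and let $Y$ be the corresponding splitting. A minimum cut crossing no other is an edge of $Y$. In particular every bead is one.

Up to complement, every minimum cut $A$ is a sum modulo two of finitely many edges of $Y$. To see this, color the vertices of $T$ with two colors so as to induce $A$, with only finitely many edges having both colors. By optimality, $A$ does not separate the ends of any component of the union of the edges heavier than $k$. So after recoloring finitely many vertices, each such component has one color. Then $A$ is the sum of the two-colored edges, all of which have weight $k$.

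For a crossing class $\mathcal C$, let $Y_{\mathcal C}$ be the union of the edges of $Y$ that are chords of $\mathcal C$. A \emph{$\mathcal C$-direction} is a direction whose cut belongs to $\mathcal C$ or is a bead of $\mathcal C$. The set of $\mathcal C$-directions at a vertex, if nonempty, is a \emph{polygon.} Its members are disjoint intervals, and two of them are \emph{adjacent} if they share a gap. By Lemma~\ref{beads}, each direction lies in at most one polygon.

\begin{lem}\label{polygon}
Let $\mathcal C$ be a crossing class.
\begin{enumerate}
\item $Y_{\mathcal C}$ is connected.
\item Any two gaps are joined by a finite chain of chords in $Y_{\mathcal C}$.
\item Under adjacency, a polygon at $v$ is either a finite cycle containing every direction at $v$, or a bi-infinite line whose stabilizer is infinite cyclic and acts by translations.
\end{enumerate}
\end{lem}

\begin{proof}
If an edge of $Y$ lies between two chords, each of its sides properly contains an interval. So it has no small side and belongs to $\mathcal C$. This proves (1).

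For (2), write the chord of the two gaps, up to complement, as $A_1+A_2$. Here $A_1$ is a sum of edges of $Y_{\mathcal C}$, and $A_2$ is a sum of the small sides of $r$ other edges. In every sufficiently fine $\mathcal C$-partition, $A_2$ is a union of at most $r$ parts. It is therefore a finite union of beads, and the chord is a sum of edges of $Y_{\mathcal C}$. The two given gaps are exactly those occurring an odd number of times as ends of these edges, so a chain of the edges joins them.

For (3), note that no direction at $v$ is the complement of a bead of $\mathcal C$, since a different direction at $v$ would then be an interval properly inside that bead. So the polygon contains all edges of $Y_{\mathcal C}$ at $v$. By (1), every chord in $Y_{\mathcal C}$ has a side inside a member of the polygon. By (2), every gap lies in or at an end of a member, and the polygon is connected under adjacency. Each member has at most two neighbors.

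Suppose that the polygon is finite. If it did not cover $\partial G$, the complement of its union would be an interval with no gap inside, that is, a bead. This bead would be an edge of $Y_{\mathcal C}$ with neither side inside a member, a contradiction. So the polygon is a cycle and contains all directions at $v$.

Suppose that it is infinite. Since a direction determines its polygon, the stabilizer of the polygon acts on it with finitely many orbits. This stabilizer is torsion-free and acts freely. So the polygon is a line and its stabilizer is an infinite cyclic group of translations.
\end{proof}

\paragraph{The surface.}
We thicken $Y$ to a simply connected $2$-complex $\tilde K$ with a free cocompact action of $G$. All choices are made equivariantly.
\begin{itemize}
\item A vertex carrying a finite polygon has trivial stabilizer. Replace it by a disc, with disjoint boundary arcs indexed in cyclic order by its directions.
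\item Replace any other vertex $v$ by a Cayley tree of $G_v$, which is a point if $G_v$ is trivial. For each infinite polygon at $v$, attach a strip $\mathbb R\times[0,1]$ along $\mathbb R\times\{0\}$ to the axis of its stabilizer. Choose disjoint arcs on $\mathbb R\times\{1\}$ indexed in order by the members of the polygon.
\item On each disc or strip, label the boundary segment between consecutive arcs by the gap they share.
\item An edge of $Y$ belonging to a crossing class lies in a polygon at both ends. Replace it by a rectangle joining the two arcs, so that labels match along its sides.
\item Keep every other edge as an edge. Where it gives a member of a polygon, attach it at the midpoint of the corresponding arc, and call this point \emph{marked.} Otherwise attach it to the Cayley tree.
\end{itemize}
The space of ends of $\tilde K$ is $\partial G$. By Lemma~\ref{polygon}(1), the discs, strips and rectangles of a class $\mathcal C$ form a simply connected surface $\tilde\Sigma_{\mathcal C}$, whose interior is open in $\tilde K$. Its \emph{free boundary} is its boundary with the marked points and the lines $\mathbb R\times\{0\}$ removed.

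Let $\Sigma$ be the quotient by $G$ of the disjoint union of these surfaces. It is compact, and possibly disconnected or nonorientable. Since $Y$ has at most $3m-3$ orbits of edges, $\Sigma$ with its marked points has one of boundedly many topological types. A homeomorphism of $\Sigma$ fixing the boundary pointwise extends by the identity to $G\backslash\tilde K$, and so defines an outer automorphism of $G$.

The components of the free boundary of $\tilde\Sigma_{\mathcal C}$ correspond bijectively to the gaps of $\mathcal C$. Indeed, each component carries one label, and each gap occurs by Lemma~\ref{polygon}(2). Moreover the edges of $Y_{\mathcal C}$ ending at a given gap form a connected set, because a chord lying between two of them also ends at that gap.

A path in $\tilde\Sigma_{\mathcal C}$ which meets the boundary only at its endpoints, both in the free boundary, determines a cut up to complement. Two ends lie on opposite sides when a line in $\tilde K$ joining them, in general position, meets the path an odd number of times.

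\begin{lem}\label{arcs}
The cut of a path joining gaps $\gamma$ and $\gamma'$ is their chord, or is empty up to complement if $\gamma=\gamma'$. A chord nested with all its translates is the cut of a lift of a simple arc in $\Sigma$.
\end{lem}

\begin{proof}
Since $\tilde\Sigma_{\mathcal C}$ is simply connected, the cut depends only on $\gamma$ and $\gamma'$, and it is additive modulo two along chains of gaps. The first claim holds for the chords in $Y_{\mathcal C}$: use an arc across a rectangle or around a marked point. By Lemma~\ref{polygon}(2) it holds in general.

Of the three ways to pair four gaps, two are realized by disjoint arcs and so give nested chords. The third must be the pairing whose chords cross. Thus if a chord is nested with its translates, the lifts of the corresponding arc in $\Sigma$ join pairwise unlinked pairs of free boundary components. By the bigon criterion, such an arc is homotopic to a simple one, keeping its endpoints in the free boundary.
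\end{proof}

\begin{lem}\label{twist}
The Dehn twist about any two-sided simple closed curve $\beta$ in the interior of $\Sigma$ is a symmetry of $N$.
\end{lem}

\begin{proof}
We may assume that $\beta$ is not null-homotopic. Its lifts to $\tilde K$ have a dual $G$-tree, and the twist agrees with an inner automorphism on each vertex stabilizer of that tree. So it suffices to show that the stabilizer $H$ of a component of $N$ fixes a vertex.

Suppose not. As $H$ is finitely generated, it contains a hyperbolic element $h$. Let $\tilde\beta$ be the lift dual to an edge of its axis, with stabilizer $\langle b\rangle$. An $h$-invariant line $\lambda$ in general position in $\tilde K$ meets $\tilde\beta$ in a finite, odd number of points. Let $\mu$ be an $h$-invariant bi-infinite edge path in $N$. Since $b$ is elliptic, $b$ and $h$ have no common nontrivial power, and so no common fixed point in $\partial G$. Hence $b^i\lambda$ leaves every compact set as $|i|\to\infty$, and there is $r$ such that $b^i\mu$ is disjoint from $\mu$ for $|i|\ge r$.

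Choose a path $\sigma$ in the surface from the free boundary to $\tilde\beta$. Let $a_j$ be the path which follows $\sigma$, runs along $\tilde\beta$ for $j$ periods, and returns along $b^j\sigma$. There is $i_0$, independent of $j$, such that $b^i\lambda$ meets $a_j$ an odd number of times whenever $i_0\le i\le j-i_0$. For these $i$, the cut of $a_j$ separates the two ends of $b^i\mu$. Its weight is therefore at least $(j-2i_0)/r$. By Lemma~\ref{arcs} its weight is at most $k$, which is a contradiction for large $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bounded}]
A minimum cut crossing no other is an edge of $Y$, and these give at most $3m-3$ splittings. By Lemma~\ref{arcs}, every other splitting under consideration is dual to a simple arc in $\Sigma$. We may slide the endpoints of the arc into a fixed finite subset of the free boundary.

By the classification of surfaces, such arcs fall into finitely many orbits under the mapping class group of $\Sigma$ relative to its boundary. Dehn twists generate that group in the orientable case \cite{FM}, and a subgroup of finite index in general \cite{Korkmaz,Stukow}. The number of orbits and the index depend only on the topological type of $\Sigma$ with its marked points. Lemma~\ref{twist} finishes the proof.
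\end{proof}

\section{Counting Optimal Trees}\label{sec:count}

We now prove the following count and deduce Theorems~\ref{free} and~\ref{vfree} from it. Implied constants depend only on the rank.

\begin{thm}\label{count}
Let $W$ be a tuple of nontrivial conjugacy classes in $F_n$, where $n\ge2$. Suppose that the edges of some free tree all have weight at most $\ell$ for $N_W$, where $\ell\ge1$. Then the optimal trees fall into $O(\ell^{2n-3})$ orbits under the stabilizer of $W$.
\end{thm}

The induction runs over all positive networks, and over trees that can be dismantled one lightest edge at a time.

\paragraph{Greedy trees.}
Let $c$ be the weight of a network over $G$. For a nontrivial free factor $H$ and a cut $B\subset\partial H$, set
\[ c_H(B)=\min\{c(A): A\cap\partial H=B\}. \]
Note that $(c_H)_{H'}=c_{H'}$ for $H'\le H$. Write $\min c_H$ for the least value of $c_H$ on a proper cut.

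We define \emph{greedy} free trees recursively. If $G$ is cyclic, the only greedy tree is the line with one orbit of edges. Otherwise $T$ is greedy for $c$ if it has a \emph{first edge} $e$ satisfying the following conditions.
\begin{enumerate}
\item[(G1)] We have $c(e)=\min c$.
\item[(G2)] Each component $T'$ left by removing the orbit of the open edge $e$ has nontrivial stabilizer $H$, and is a greedy $H$-tree for $c_H$.
\item[(G3)] Each edge $f$ of such a component satisfies $c(X_f)=c_H(X_f\cap\partial H)$.
\end{enumerate}
A greedy tree in rank $m$ has at most $2m-1$ orbits of edges.

\begin{lem}\label{togreedy}
A free tree $T$ with $\kappa_T=\kappa$, possibly with vertices of valence two, collapses to a greedy tree.
\end{lem}

\begin{proof}
Starting from $G\backslash T$, repeatedly choose a noncontractible component of what remains and delete a lightest edge of its core. Eventually a forest is left. Collapse this forest in $G\backslash T$.

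Suppose that $f$ was deleted from a component with fundamental group $H_f$. Since $\kappa_T=\kappa$, any cut separating $\partial H_f$ has weight at least $c(f)$. So for the group $H\ge H_f$ of any earlier component containing $f$,
\[ c(f)\ge c_H(f)\ge c_{H_f}(f)\ge\min c_{H_f}\ge c(f). \]
This gives (G1) and (G3) at every stage. After the collapse, each component that arose equals its own core, because its remaining edges were deleted from cores. Finally, deleting an edge from a core of rank at least two leaves only noncontractible components. Thus (G2) holds by induction.
\end{proof}

An equivariant map from the vertices of $N$ to those of a splitting is \emph{taut} if, for each edge $e$, exactly $c(e)$ edges of $N$ have their endpoints sent to opposite sides of $e$. There can never be fewer. A splitting is \emph{taut} if it admits such a map. Every free tree is taut for $N_W$: send the vertices of each line to the corresponding axis.

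\begin{prop}\label{induction}
For a positive network over a free group of rank $m\ge2$, the taut greedy trees whose edges have weight at most $\ell$ fall into $O(\ell^{2m-3})$ orbits under symmetries.
\end{prop}

By Proposition~\ref{bounded}, it is enough to count those trees whose first edge defines a given one-edge splitting $Y$. Call them \emph{admissible,} and assume that one exists.

For a vertex $v$ of $Y$, let $D_v$ be its set of directions. This is a free $G_v$-set with $r$ orbits, where $r=2$ if $G\backslash Y$ is a loop and $r=1$ otherwise. A tree refining $Y$ is determined by a pair $(T_v,\alpha)$ for one vertex $v$ in each orbit. Here $T_v$ is the $G_v$-tree lying over $v$, and the equivariant map $\alpha\colon D_v\to T_v$ records the vertices at which edges are attached. Call a pair \emph{admissible} if it comes from an admissible tree.

\paragraph{Vertex networks.}
Fix a taut map $p$ from $N$ to $Y$, obtained by collapsing some admissible tree. Subdividing $N$ does not change its weight, its symmetries or its taut trees. So we may extend $p$ to send each edge of $N$ to a vertex or a half-edge of $Y$, in such a way that the midpoint of each edge of $Y$ has exactly $k=\min c$ preimages. Each of these is a vertex of valence two, with one edge on either side.

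For $d\in D_v$, let $P_d\subset\widehat N$ consist of $X_d$ and the vertices sent to the midpoint of $d$ or beyond. These sets are disjoint and clopen, and $\delta(P_d)=k$. Contract each $P_d$ to a vertex $s_d$, discarding the edges inside it. The result is a network $N_v$ over $G_v$. We identify $d$ with $s_d$.

\begin{lem}\label{vertex}
The network $N_v$ has the following properties.
\begin{enumerate}
\item Its weight is $c_{G_v}$. In particular it is positive.
\item For each admissible pair $(T_v,\alpha)$, the map $\alpha$ extends to a taut map from $N_v$ to $T_v$.
\item Each symmetry $(\Phi,\theta)$ of $N_v$ extends to a symmetry of $N$ preserving $Y$. Twisting a refinement of $Y$ by this extension twists the action on $T_v$ by $\Phi$ and replaces $\alpha$ by $\alpha\theta$. The pair at the other vertex orbit, if there is one, is unchanged.
\end{enumerate}
\end{lem}

\begin{proof}
Clopen subsets of $\widehat N_v$ correspond, with the same value of $\delta$, to clopen subsets of $\widehat N$ dividing no $P_d$. An arbitrary clopen set $P\subset\widehat N$ divides only finitely many $P_d$. If $P$ meets $X_d$, then $P\cap P_d$ induces a proper cut. So $\delta(P\cap P_d)\ge k=\delta(P_d)$, and \eqref{sub} for $\delta$ gives
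\[ \delta(P\cup P_d)\le\delta(P). \]
The same applies to $P^c$. Hence each $P_d$ can be moved wholly to a side of $P$ that meets $X_d$, without increasing $\delta(P)$ or changing $P\cap\partial G_v$. This proves (1).

For (2), take a taut map to an admissible tree giving the pair, and compose it with the projection to $T_v$. Use this map on the ordinary vertices of $N_v$, and use $\alpha$ on $D_v$. For an edge $f$ of $T_v$, the resulting clopen set is obtained from the original one by moving each $P_d$ to the side containing $X_d$. So it has $\delta\le c(f)$, and $c(f)=c_{G_v}(f)$ by (G3).

For (3), let $N^v$ be the part of $N$ lying over the closed half-edges at $v$. It has the same edges as $N_v$, so $\theta$ acts on it. If $\theta(s_d)=us_d$, then $\theta$ acts as $u$ on each edge at $s_d$.

Suppose first that $G=G_v*\langle t\rangle$. Let $d_1$ point from $v$ to $tv$ and $d_2$ from $v$ to $t^{-1}v$, and write $\theta(d_i)=u_id_i$. Set $\Phi(t)=u_1tu_2^{-1}$, and extend $\theta$ from $N^v$ by twisted equivariance. Over the midpoint of $d_1$ the two resulting formulas both give $s\mapsto u_1s$, so the extension is well defined.

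Suppose instead that $G=G_v*G_w$. Let $d_1$ point from $v$ to $w$, with $\theta(d_1)=u_1d_1$. Extend $\Phi$ as conjugation by $u_1$ on $G_w$, extend $\theta$ as multiplication by $u_1$ on $N^w$, and again use twisted equivariance. In both cases the effect on pairs is as stated.
\end{proof}

\paragraph{Attaching points.}
Now fix $T_v$. Symmetries preserve admissibility, so by Lemma~\ref{vertex}(3) we may use the symmetries of $N_v$ to normalize $\alpha$.

\begin{lem}\label{path}
Fix $d\in D_v$. As $(T_v,\alpha)$ ranges over admissible pairs, any three of the vertices $\alpha(d)$ lie on a common geodesic.
\end{lem}

\begin{proof}
Otherwise three of them span a nondegenerate tripod. Let $f_1,f_2,f_3$ be the directions at its center pointing toward them, with pairwise disjoint cuts $B_i\subset\partial G_v$. Let $A_i\subset\partial G$ be the cut of $f_i$ in the $i$th admissible tree. Then $A_i\supset X_d$ and $A_i\cap\partial G_v=B_i$. Also $c(A_i)=c_{G_v}(B_i)$ by (G3).

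The set $A_i\setminus\bigcup_{j\ne i}A_j$ also meets $\partial G_v$ in $B_i$, so its weight is at least $c(A_i)$. By \eqref{star}, the cut $A_1\cap A_2\cap A_3$ has weight zero. But it contains $X_d$ and misses $\partial G_v$, which contradicts positivity.
\end{proof}

\begin{lem}\label{length}
Let $L=2m\ell$. There are orbit representatives $d_i\in D_v$, for $1\le i\le r$, and segments $J_i\subset T_v$ of length at most $8L$ with the following property. Every admissible $\alpha$ can be changed, by a symmetry of $N_v$ of the form $(\mathrm{id},\theta)$, so that $\alpha(d_i)\in J_i$ for each $i$.
\end{lem}

\begin{proof}
By Lemma~\ref{path}, it suffices to confine each $\alpha(d_i)$ to a set of diameter at most $8L$.

Extend $\alpha$ to a taut map. Give each edge of $N_v$ the length of the segment joining the images of its endpoints. By double counting, the total length of $G_v\backslash N_v$ equals the total weight of $G_v\backslash T_v$, which is at most $L$.

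Choose $d_1$, let $N_1$ be the component of $N_v$ containing it, and let $H$ be the stabilizer of $N_1$. If $H$ were trivial, then $N_1$ would be finite, and its preimage in $\widehat N$ would induce a proper cut of weight zero. So $H\ne1$. A maximal tree in $H\backslash N_1$ gives a basis of $H$, independent of $\alpha$, represented by loops at $d_1$ that cross each edge at most twice. Each basis element moves $x=\alpha(d_1)$ by at most $2L$. Hence its translation length is at most $2L$, and $x$ lies within $L$ of its axis.

Suppose that $H$ is not cyclic. The axes of two basis elements overlap in length less than $4L$, since otherwise a nontrivial commutator would fix a point. The points within $L$ of both axes form a set of diameter at most $6L$.

Suppose that $H=\langle h\rangle$. Multiplication by $h$ on $N_1$ extends equivariantly to a symmetry $(\mathrm{id},\theta)$ which fixes the components outside the orbit of $N_1$. It replaces $x$ by $hx$. A power of it therefore moves $x$ into a fixed ball of radius $2L$.

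If $r=2$ and the second orbit of directions misses $N_1$, treat its component independently in the same way. Otherwise choose $d_2\in N_1$ at the end of a path from $d_1$ that embeds in the quotient. Then $\alpha(d_2)$ lies within $L$ of $\alpha(d_1)$.
\end{proof}

\paragraph{Example~\ref{example} continued.}
For $ba^pba^{p-q}$, the first edge is labeled $b$ and $T_v$ is the axis of $a$. The $q+1$ minimal words listed earlier correspond to the successive relative positions of the two attaching points on this axis.

\begin{proof}[Proof of Proposition~\ref{induction}]
We induct on $m$. Let $m_v<m$ be the rank of $G_v$. We claim that the admissible pairs at $v$ fall into $O(\ell^{2m_v-3+r})$ orbits under the symmetries of $N_v$.

Suppose that $m_v\ge2$. By (G2), (G3) and Lemma~\ref{vertex}, $T_v$ is a taut greedy tree for the positive network $N_v$, with weights at most $\ell$. By induction there are $O(\ell^{2m_v-3})$ choices for it up to symmetry. For each, Lemma~\ref{length} leaves $O(\ell^r)$ choices of $\alpha$.

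If $m_v=1$, then $T_v$ is a fixed line. Translating both attaching points, or the only one, gives an isomorphic pair. So Lemma~\ref{length} leaves $O(\ell^{r-1})$ choices. This proves the claim.

By Lemma~\ref{vertex}(3), the number of orbits of admissible trees is at most the product of these bounds over the vertices of $G\backslash Y$. If that graph is a loop, the exponent is $2(m-1)-3+2=2m-3$. Otherwise it is $(2m_v-2)+(2m_w-2)=2m-4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
The weights in an optimal tree are values of $\kappa$, so they are at most $\ell$. Orbits of free trees under the stabilizer of $W$ are the same as isomorphism classes of \emph{decorated graphs:} quotient graphs together with the ordered tuple of oriented immersed loops representing $W$.

If $N_W$ is positive, each optimal tree collapses to a taut greedy tree by Lemma~\ref{togreedy}. A greedy tree has boundedly many refinements, so Proposition~\ref{induction} gives the result.

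In general, let $T$ be optimal and consider the union of its edges of positive weight. Let $T_i$ represent the orbits of its components, with stabilizers $G_i$ of ranks $m_i$. Since all edges are active, $T_i$ is a minimal $G_i$-tree. The free factor system $\{[G_i]\}=\mathcal F_0(T)$ is determined by $\kappa$, so it does not depend on $T$. It carries $W$, dividing it into tuples $W_i$ in the $G_i$.

The edges of $T_i$ have the same weights for $W_i$ as for $W$. Using the projection $T\to T_i$, every cut of $\partial G_i$ extends to a cut of $\partial F_n$ of the same weight. Hence $N_{W_i}$ is positive, and $\kappa_{T_i}=\kappa$ for this network. By the argument above, the decorated graph $G_i\backslash T_i$ has $O(\ell^{2m_i-3})$ possibilities if $m_i\ge2$, and boundedly many if $m_i=1$. The decorated graph $F_n\backslash T$ is obtained from these by adding boundedly many undecorated vertices and edges. As $\sum m_i\le n$, the total exponent is at most $2n-3$.
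\end{proof}

\paragraph{The algorithms.}
It remains to translate the count back into words.

\begin{proof}[Proof of Theorem~\ref{free}]
A minimal tuple in the orbit of $W$ is obtained by writing $W$ in a basis whose Cayley tree has least total weight. By Proposition~\ref{connect}(3), this tree is a collapse of an optimal one. So the tuple is determined by one of the $O(\ell^{2n-3})$ decorated graphs of Theorem~\ref{count}, a maximal tree in that graph, and a labeling and orientation of the remaining edges. This gives the bound.

Whitehead's algorithm shortens its inputs in time $O(\ell^2)$. It then applies boundedly many automorphisms to each minimal tuple it finds. Each result can be cyclically reduced, rotated into lexicographically least form and looked up in a trie in time $O(\ell)$. The total is $O(\ell^{2n-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vfree}]
Here constants may depend on $V$. Conjugacy in $V$ can be tested in polynomial time \cite{EH}. If $V$ is finite or virtually cyclic, then $\out(V)$ is finite and we are done. Otherwise fix a characteristic free subgroup $F$ of rank $n\ge2$ and finite index $d$, and a transversal for $F$ containing $1$.

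Given a tuple $U$, let $W$ be the tuple of $F$-conjugacy classes of the elements $qu^dq^{-1}$. Here $u$ runs over representatives of the entries of infinite order, and $q$ runs over the transversal. The weight of $N_W$ is $V$-invariant and depends only on $U$. We use it to speak of trees that are optimal for $U$.

\emph{States.} The quotient graphs of groups of $V$-trees have boundedly many edges and groups of order at most $d$. So there are finitely many $\aut(V)$-orbits of $V$-trees; choose representatives $T_1,\dots,T_s$. Each has finite stabilizer in $\out(V)$, because $F\backslash T_i$ is a finite graph and only finitely many automorphisms of $V$ are the identity on $F$. Hence, up to inner automorphisms, there are finitely many triples $(i,j,\Psi)$ with $\Psi(T_i)$ compatible with $T_j$. These finite data are built into the algorithm.

A \emph{state} is a pair $(i,U)$. It is \emph{optimal} if $T_i$ is optimal for $U$. Its \emph{neighbors} are the states $(j,\Psi(U))$ for the triples above. The weights in $T_i$ and in its finitely many refinements are found by writing $W$ as immersed loops. These finite weighted graphs determine the active edges and the numbers $\tau_j$. So by Lemma~\ref{improve}, we can test optimality and perform a move in polynomial time.

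\emph{The search.} Let $U$ and $U'$ have total length $\ell$. By Proposition~\ref{connect}(1), $O(\ell)$ moves take each of them to an optimal state. Starting from the first of these states, explore all optimal states that can be reached through optimal neighbors. By Proposition~\ref{connect}(2), the second is found if and only if $U$ and $U'$ lie in the same orbit. In every state retained the weights are $O(\ell)$, so cyclic reduction keeps the tuple at length $O(\ell)$.

\emph{The number of states.} By Theorem~\ref{count}, as $\Phi$ ranges over the automorphisms for which $(i,\Phi(U))$ is optimal, the ordered tuple $\Phi(W)$ takes $O(\ell^{2n-3})$ values. We claim that $\Phi(U)$ is determined by $\Phi(W)$, together with the action of $\Phi$ on $V/F$ and on the finitely many conjugacy classes of elements of finite order.

Indeed, suppose that $\Psi$ fixes $W$ and acts trivially on $V/F$, and let $u$ be one of the chosen representatives of infinite order. Some $F$-conjugate $u'$ of $\Psi(u)$ satisfies $u'^d=u^d$ and $u'\in uF$. Then $u$ and $u'$ translate the same axis in $T_i$ in the same way. So $u^{-1}u'$ is an element of $F$ fixing a point, and $u'=u$. This proves the claim. The search therefore visits $O(\ell^{2n-3})$ states and runs in polynomial time.
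\end{proof}

\end{document}
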